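\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Burnside groups with strong property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\disp}{disp}

\begin{document}

\begin{abstract}
For every large enough $n$ we construct an infinite, finitely generated, simple $n$-periodic group with Lafforgue's strong property (T). The same group has fixed points for all uniformly Lipschitz affine actions on all uniformly curved Banach spaces, and in particular on $L^p$-spaces for every $p\in(1,\infty)$. These groups are quotients of a single acylindrically hyperbolic group with strong property (T). It follows that every countable group embeds in a finitely generated group with strong property (T), and that the property is not open in the space of marked groups.
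\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Kazhdan's property (T) is found in very different places: it holds for higher rank lattices, for many hyperbolic groups, and for many infinite torsion groups. Lafforgue's \emph{strong} property (T) \cite{Laf08}, which allows representations of small exponential growth in place of unitary ones, has so far appeared to belong to higher rank. It is known for higher rank simple groups over local fields and their lattices by work of Lafforgue, Liao, de Laat and de la Salle \cite{Laf08,Liao,dLdlS15,dlS19}, and for cocompact lattices on $\tilde A_2$-buildings by work of L\'ecureux--de la Salle--Witzel \cite{LSW}. To our knowledge, all infinite finitely generated examples in the literature derive from these.

In the other direction, Lafforgue showed that infinite hyperbolic groups never have strong property (T) \cite{Laf08}, and Lajoinie-Mazel extended this to relatively hyperbolic groups \cite{Laj}. Haettel proved that higher rank lattices have no non-elementary action on any hyperbolic space \cite{Hae}. This leaves open whether strong property (T) can occur away from higher rank, and in particular whether an infinite torsion group or an acylindrically hyperbolic group can have it.

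In this paper we show that both can, and that the torsion groups may be taken to have bounded exponent. A group $G$ is \emph{$n$-periodic} if its subgroup $G^n$ generated by all $n$-th powers is trivial. We write $|g|$ for word length in a finitely generated group.

\begin{definition}\label{def:strong}
A finitely generated group $G$ has \emph{strong property (T) with respect to} a class $\cE$ of Banach spaces if there is $\eta>0$ such that for every $C\geq1$ there are finitely supported symmetric probability measures $m_1,m_2,\ldots$ on $G$ with the following property. For every representation $\pi$ of $G$ on a space in $\cE$ satisfying
\[
\|\pi(g)\|\leq Ce^{\eta|g|}\quad\text{for all }g\in G,
\]
the operators $\pi(m_j)$ converge in norm, uniformly in $\pi$, to a projection onto the subspace of invariant vectors. \emph{Strong property (T)} refers to the class of Hilbert spaces.
\end{definition}

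Lafforgue asks for a real self-adjoint idempotent, in the corresponding completion of the group algebra, which acts as such a projection. The limit of the $m_j$ provides one. The property is clearly inherited by quotients.

Following Pisier \cite{Pis}, for a Banach space $E$ let $\Delta_E(\epsilon)$ be the supremum of the norms on $\ell^2(E)$ of the finite real square matrices that have norm at most $1$ on $\ell^1$ and on $\ell^\infty$, and at most $\epsilon$ on $\ell^2$. The space $E$ is \emph{uniformly curved} if $\Delta_E(\epsilon)\to0$ as $\epsilon\to0$. For $0<\theta\leq1$ and $M\geq1$, let $\cE(\theta,M)$ be the class of spaces with $\Delta_E(\epsilon)\leq M\epsilon^\theta$ for all $\epsilon>0$. Hilbert spaces lie in $\cE(1,1)$. By interpolation, every space isomorphic to a subquotient of a commutative or non-commutative $L^p$-space, $1<p<\infty$, lies in some $\cE(\theta,M)$.

We can now state our main result.

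\begin{theorem}\label{thm:main}
There exists $n_0$ so that for every $n\geq n_0$ there is an infinite, finitely generated, simple $n$-periodic group with the following properties.
\begin{enumerate}
\item It has strong property (T) with respect to $\cE(\theta,M)$ for all $\theta$ and $M$.
\item Each of its affine actions with uniformly bounded linear part on a uniformly curved Banach space has a fixed point.
\end{enumerate}
\end{theorem}

The closest earlier result is due to Gruber and Mackay \cite[Corollary 1.3]{GM}. For every large $n$ and every $p_0<\infty$ they find an infinite $n$-periodic group, depending on $p_0$, whose isometric actions on $L^p$-spaces have fixed points for $1<p\leq p_0$. Without a bound on the exponent much more is known about fixed points: see \cite{NS,MO} for groups with fixed points on all $L^p$-spaces, and \cite{dLdlS21,Opp26} for random groups acting on uniformly curved spaces. Oppenheim \cite{Opp17} obtains, for various groups generated by finite subgroups, a weakening of strong property (T) in which the constant $C$ may not be taken large. What is hard in Definition~\ref{def:strong} is that one rate $\eta$ must serve for every $C$.

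\medskip

We pass to periodic groups by the following theorem of Coulon--Gruber and Coulon, in the form given in \cite[Theorem 1.4]{GM}. Recall that an action on a metric space is \emph{acylindrical} if for every $\epsilon$ there are $L$ and $N$ such that, for any two points at distance at least $L$, at most $N$ group elements move both points by at most $\epsilon$. We call it \emph{purely loxodromic} if the identity is the only element that is not loxodromic.

\begin{theorem}[{\cite[Proposition 4.1]{CG}, \cite[Theorem 5.7]{Cou}}]\label{thm:quotient}
Let $G$ have a non-elementary, acylindrical and purely loxodromic action on a hyperbolic geodesic space. Then $G/G^n$ is infinite for all $n\geq n_0$, where $n_0$ depends only on the hyperbolicity and acylindricity constants.
\end{theorem}

The idea we take from \cite{GM} is that these constants can stay bounded along a family of presentations whose spectral gaps get better and better. The reason is that, however large the presentation, all but boundedly many nearby translates of a geodesic are forced to run into it. We apply this to infinitely many presentations imposed on one and the same group, and obtain the following.

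\begin{theorem}\label{thm:G}
There is a six-generated torsion-free group $G$ such that:
\begin{enumerate}
\item[(a)] $G$ is a direct limit of hyperbolic groups along epimorphisms, and has no non-trivial finite quotient;
\item[(b)] $G$ has properties (1) and (2) of Theorem~\ref{thm:main};
\item[(c)] $G$ has a non-elementary, acylindrical and purely loxodromic action on a hyperbolic graph.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} follows. Indeed, by (c) and Theorem~\ref{thm:quotient}, the finitely generated group $G/G^n$ is non-trivial for $n\geq n_0$, so it has a simple quotient. This quotient is infinite by (a), and it inherits (1) and (2).

Theorem~\ref{thm:G} also shows that strong property (T) is much more widespread than the previous examples suggest.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Every countable group embeds in a finitely generated group with strong property (T).
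\item Every finitely generated acylindrically hyperbolic group has an acylindrically hyperbolic quotient with strong property (T).
\item The group $G$ is not a quotient of any finitely presented group with strong property (T). In particular, strong property (T) is not open in the space of marked groups.
\end{enumerate}
\end{corollary}

\begin{proof}
Acylindrically hyperbolic groups are SQ-universal \cite{DGO}, and any two finitely generated ones have a common acylindrically hyperbolic quotient \cite{Hull}. This gives (1) and (2). A finitely presented group that maps onto $G$ also maps onto one of the infinite hyperbolic groups in Theorem~\ref{thm:G}(a), and these do not have strong property (T) \cite{Laf08}.
\end{proof}

Part (3) contrasts with Shalom's theorem that property (T) is open \cite{Sha}.

\medskip

The group $G$ is a graphical small cancellation group. That labelled expanders can be used to impose property (T) is an idea of Gromov \cite{Gro03}, see also \cite{Sil,NS}. In place of a random labelling of a graph of bounded degree, we take a graph of large degree $D$ and bounded diameter, and impose many labellings of it, indexed by the affine maps of a finite field. Any two labels are then almost independent, which gives a contraction by a power of $D$. Any three labels determine where they are read, which gives small cancellation. Moreover, the labels can be written as words of length $O(\log D)$ in six fixed generators. A representation as in Definition~\ref{def:strong} therefore costs a factor of only $C^2D^{O(\eta)}$, and for large $D$ the contraction wins.

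Our restriction on the Banach spaces comes from the need for expanders of large girth. Lafforgue's examples in \cite{Laf09} satisfy more, so we ask:

\begin{question}
Is there an infinite periodic group, or an acylindrically hyperbolic group, with strong property (T) with respect to each Banach space of non-trivial type?
\end{question}

\begin{remark}
For $n$ with a large odd divisor, Theorem~\ref{thm:quotient}, and hence Theorem~\ref{thm:main}, relies only on \cite{CG}. The remaining exponents use \cite{Cou}.
\end{remark}

We construct $G$ and prove part (a) of Theorem~\ref{thm:G} in Section~\ref{sec-labels}. Parts (b) and (c) are proved in Sections~\ref{sec-average} and~\ref{sec-geodesics}.

\section{Labelled expanders}\label{sec-labels}

We first recall some language from graphical small cancellation theory \cite{Oll,Gru}. A \emph{labelled graph} $\Theta$ has oriented edges, each marked by an element of a set $S$, so that each path reads a word in $S\cup S^{-1}$. It is \emph{reduced} if every path without backtracking reads a reduced word. A \emph{piece} is a path without backtracking whose label is also read on a different path. The group defined by $\Theta$ is
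\[
G(\Theta)=\langle S\mid\text{labels of closed paths in }\Theta\rangle.
\]
A word has \emph{period} $\tau\geq1$ if any two of its letters at distance $\tau$ agree.

We use the generating set $S=\{a_0,a_1,b_0,b_1,s,t\}$. Our graph $\Theta$ is a disjoint union of finite graphs, which come in infinitely many \emph{scales}. Each scale is built from one of the following expanders.

\begin{lemma}\label{lem:graphs}
There is a constant $K_1$ so that for infinitely many even $D$ there is a connected $D$-regular graph $\Gamma$, with vertex set $V$, such that
\[
\girth\Gamma\geq1200,\qquad |V|\leq D^{K_1},\qquad \diam\Gamma\leq K_1,\qquad \|A-J\|_{\ell^2(V)}\leq 2D^{-1/2}.
\]
Here $A$ averages a function over the neighbours of each vertex, and $J$ averages it over $V$.
\end{lemma}

\begin{proof}
Let $p\equiv1\pmod 4$ be a large prime, and let $q$ be the least prime with $q\equiv1\pmod{4p^{600}}$. By Linnik's theorem \cite{Lin}, $q$ is at most a fixed power of $p$. By quadratic reciprocity, $p$ is a square modulo $q$. The graph $X^{p,q}$ of Lubotzky--Phillips--Sarnak \cite{LPS} is then connected and regular of degree $D=p+1$. It has $q(q^2-1)/2$ vertices and girth at least $2\log_pq\geq1200$, and its adjacency eigenvalues other than $D$ have absolute value at most $2\sqrt p$. Finally, every entry of $A^m$ is at least $|V|^{-1}-(2D^{-1/2})^m$, which is positive for some $m$ independent of $p$.
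\end{proof}

Fix such a graph $\Gamma$. Using an Euler circuit, orient its edges so that $D/2$ edges leave each vertex. We write $\Gamma^{(1)}$ for the set of edges, and $e_-,e_+$ for the initial and terminal vertices of an edge $e$. Let
\[
I=\Gamma^{(1)}\sqcup\{\iota_0,\iota_1\}\sqcup\bigl(S\times\Z/300\Z\bigr).
\]
The indices outside $\Gamma^{(1)}$ will be used for some additional relations. Choose a prime $P$ with $3|I|^6<P\leq6|I|^6$.

\begin{lemma}\label{lem:omega}
There is a set $\Omega$ of injective maps $I\to\F_P$ such that:
\begin{enumerate}
\item for distinct $i,j\in I$ and distinct $x,y\in\F_P$, exactly one $\omega\in\Omega$ has $\omega(i)=x$ and $\omega(j)=y$;
\item for $\omega\in\Omega$ and distinct $i,j,k\in I$, the triple $(\omega(i),\omega(j),\omega(k))$ determines both $(i,j,k)$ and $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the rational functions $(X_k-X_i)/(X_j-X_i)$ over $\F_P$, one for each ordered triple of distinct indices. They are pairwise distinct, since the numerator and the denominator are coprime and determine $\{i,k\}$ and $\{i,j\}$. Clear denominators in all their pairwise differences, and multiply the results together with all the differences $X_i-X_j$. We get a non-zero polynomial of degree at most $2|I|^6+|I|^2<P$, so it is non-zero at some point $(x_i)\in\F_P^I$. Thus the $x_i$ are distinct, and the ratio $(x_k-x_i)/(x_j-x_i)$ determines $(i,j,k)$.

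Let $\Omega$ consist of the maps $i\mapsto\alpha x_i+\beta$, where $\alpha,\beta\in\F_P$ and $\alpha\neq0$. Then (1) holds. Affine maps preserve the ratios above, so (2) follows.
\end{proof}

\medskip
\noindent{\bf Words.}
Let $r=\lceil\log_2P\rceil$; note that $r\geq6$. The Thue--Morse word in the letters $a,b$ is cube-free. Attaching subscripts $0,1$ in all possible ways to its first $r$ letters gives $2^r$ positive cube-free words of length $r$. Choose distinct words $w_x$, $x\in\F_P$, among them, and set
\[
u_x=w_x\,(s\,w_x\,t)\,w_x .
\]
We call the subword in brackets the \emph{core} of $u_x$. (Thue--Morse words separated by a marker letter are also used to avoid powers in \cite[Section 2]{CG}.) Since $P$ is at most a fixed power of $D$, there is a constant $K$, independent of $D$, with
\begin{equation}\label{eq:length}
(3r+2)\diam\Gamma\leq K\log D .
\end{equation}

\medskip
\noindent{\bf The graphs $\Gamma_\omega$.}
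For $\omega\in\Omega$, subdivide each edge $e$ of $\Gamma$ and label it by $u_{\omega(e)}$. The $D$ segments of length $r$ issuing from a vertex of $\Gamma$ read distinct reduced words of the form $w_x^{\pm1}$. Identify their common initial subpaths, so that they form a tree with $D$ leaves, and do this at every vertex. Call the result $\Gamma_\omega$. It consists of one tree for each vertex of $\Gamma$ and one core for each edge. It is reduced, because $s$ and $t$ do not occur in the trees.

\medskip
\noindent{\bf The cycles $\Lambda_{\omega,z}$.}
For $\omega\in\Omega$ and $z\in S$, let $\Lambda_{\omega,z}$ be the cycle labelled by the cyclic reduction of
\begin{equation}\label{eq:cycle}
z\prod_{j=1}^{300}u_{\omega(z,j)}\,u_{\omega(\iota_0)}\,u_{\omega(\iota_1)}^{-1}\,u_{\omega(z,j)}^{-1}.
\end{equation}
The word between two cyclically consecutive cores is either $w_x^{\pm1}w_y^{\pm1}$ with $x\neq y$, or $w_x^{-1}zw_y$. It reduces to a non-empty word that neither begins nor ends with $s^{\pm1}$ or $t^{\pm1}$. So all $1200$ cores survive the reduction.

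\begin{definition}\label{def:G}
Choose infinitely many degrees $D$ from Lemma~\ref{lem:graphs} for which the numbers $r$ are pairwise distinct; these are the \emph{scales}. Let $\Theta$ be the disjoint union, over all scales, of all the $\Gamma_\omega$ and all the $\Lambda_{\omega,z}$. Let $G=G(\Theta)$.
\end{definition}

The constants in the next statement do not depend on the scale.

\begin{proposition}\label{prop:pieces}
The labelled graph $\Theta$ is reduced, and:
\begin{enumerate}
\item a piece in a component $\Theta_0$ of $\Theta$ has length less than $\girth(\Theta_0)/100$;
\item an embedded path in $\Theta$ whose label has period $\tau$ has length less than $100\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have seen that $\Theta$ is reduced. A path without backtracking alternates between cores and \emph{gaps}. A core has length $r+2$ and a gap has length at most $2r+1$. The label of either is a concatenation of at most three cube-free words.

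Cores can be recognised from the label of the path: they correspond to the subwords $(swt)^{\pm1}$ with $w$ a positive word in $a_0,a_1,b_0,b_1$. Indeed, an edge labelled $s$ that does not begin a core is the edge $z=s$ in \eqref{eq:cycle}, and this is followed by $w_ys$ for some $y$.

Suppose that a path without backtracking contains three consecutive full cores. Their labels determine $r$, hence the scale, and a triple $(\omega(i),\omega(j),\omega(k))$, where $i,j,k\in I$ are the indices of the cores. In $\Gamma_\omega$ these indices are three consecutive edges of a path without backtracking in $\Gamma$. In $\Lambda_{\omega,z}$, writing $c_l=(z,l)$, they form one of the triples
\[
(c_l,\iota_0,\iota_1),\quad(\iota_0,\iota_1,c_l),\quad(\iota_1,c_l,c_{l+1}),\quad(c_l,c_{l+1},\iota_0)
\]
or its reverse, and all of these triples are different. In both cases $i,j,k$ are distinct, and together with $\omega$ they determine the three cores in $\Theta$. By Lemma~\ref{lem:omega}(2), and as $\Theta$ is reduced, the path is determined by its label.

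So a piece contains at most two full cores. It therefore lies in a path made of at most four cores and three gaps, and has length at most $10r+11<12r$. Every embedded cycle at this scale crosses at least $1200$ cores, and so has length more than $1200r$. This proves (1). We also see that the label of a piece is a concatenation of at most $21$ cube-free words.

Now let an embedded path of length at least $100\tau$ have a label of period $\tau$. Deleting its first $\tau$ edges, or its last $\tau$ edges, gives two different paths with the same label. So there is a piece of length at least $99\tau$ whose label has period $\tau$. A cube-free word of period $\tau$ is shorter than $3\tau$, so this piece is shorter than $63\tau$. This contradiction proves (2).
\end{proof}

By Proposition~\ref{prop:pieces}(1), $\Theta$ satisfies the graphical $C'(1/100)$ condition. Hence $G$ is torsion-free, and any finite union of components of $\Theta$ defines a hyperbolic group \cite[Section 2]{Gru}; see also \cite{Oll}. We also note from \eqref{eq:cycle} that
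\begin{equation}\label{eq:generate}
\text{at each scale, the elements $u_x$, $x\in\F_P$, generate $G$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:G}(a)]
The group $G$ is the direct limit of the hyperbolic groups defined by the first $m$ scales. Let $\phi$ be a homomorphism from $G$ to a finite group. At a large enough scale there are $x\neq y$ with $\phi(u_x)=\phi(u_y)$. Choose $\omega$ with $\omega(\iota_0)=x$ and $\omega(\iota_1)=y$. The relation \eqref{eq:cycle} then gives $\phi(z)=1$ for every $z\in S$.
\end{proof}

\section{Averaging inequalities}\label{sec-average}

We show that averaging over the elements $u_x$ of one scale brings a point much closer to being fixed.

Fix a scale, and let $G$ act by continuous affine maps $\xi\mapsto g\cdot\xi$ on a Banach space $E$, with linear part $\pi$. We give finite sets their uniform probability measures, and the norm of an $E$-valued function on such a set is its $L^2$-norm. Let
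\[
\mu=\frac1{2P}\sum_{x\in\F_P}\bigl(\delta_{u_x}+\delta_{u_x^{-1}}\bigr),
\qquad
\disp(\xi)=\Bigl(\frac1P\sum_{x\in\F_P}\|u_x\cdot\xi-\xi\|^2\Bigr)^{1/2},
\]
and write $\mu\cdot\xi$ for the $\mu$-average of the points $g\cdot\xi$. Let $\kappa$ be the norm of $A-J$ on $L^2(V;E)$. The matrix $(A-J)/2$ has norm at most $1$ on $\ell^1$ and $\ell^\infty$, so Lemma~\ref{lem:graphs} gives
\begin{equation}\label{eq:kappa}
\kappa\leq2\Delta_E(D^{-1/2}).
\end{equation}
The main estimate of this section is the following.

\begin{proposition}\label{prop:contract}
Suppose that $\kappa\leq\frac12$, and let $B\geq1$ satisfy $\|\pi(g)\|\leq B$ whenever $|g|\leq K\log D$. Then for every $\xi\in E$,
\[
\disp(\mu\cdot\xi)\leq B^2\Bigl(4\kappa+\frac8D\Bigr)\disp(\xi)
\qquad\text{and}\qquad
\|\mu\cdot\xi-\xi\|\leq B\disp(\xi).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:G}(b)]
Suppose first that at some scale
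\begin{equation}\label{eq:half}
B^2(4\kappa+8/D)\leq\tfrac12 .
\end{equation}
Then $\kappa\leq\frac12$, and for the convolution powers $\mu^j$ Proposition~\ref{prop:contract} gives
\[
\disp(\mu^j\cdot\xi)\leq2^{-j}\disp(\xi),\qquad
\|\mu^{j+1}\cdot\xi-\mu^j\cdot\xi\|\leq2^{-j}B\disp(\xi).
\]
So $\mu^j\cdot\xi$ converges to a point fixed by every $u_x$. By \eqref{eq:generate}, this point is fixed by $G$.

If the action is linear, then $\disp(\xi)\leq2B\|\xi\|$. Hence $\pi(\mu^j)$ converges to an operator $\Pi$, with $\|\pi(\mu^j)-\Pi\|\leq2^{2-j}B^2$. The image of $\Pi$ consists of invariant vectors, and $\Pi$ fixes every invariant vector. So $\Pi$ is a projection onto the invariant vectors.

It remains to choose a scale at which \eqref{eq:half} holds. For property (2), take $B=\sup_g\|\pi(g)\|$. As $E$ is uniformly curved, \eqref{eq:kappa} shows that $\kappa\to0$ as $D\to\infty$, and any large scale will do.

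For property (1), set $\eta=\theta/(8K)$. If $E\in\cE(\theta,M)$ and $\|\pi(g)\|\leq Ce^{\eta|g|}$, then we may take $B=CD^{\theta/8}$, and $\kappa\leq2MD^{-\theta/2}$. Thus
\[
B^2(4\kappa+8/D)\leq8(M+1)C^2D^{-\theta/4}.
\]
So \eqref{eq:half} holds at a scale that depends only on $\theta$, $M$ and $C$. The measures $m_j=\mu^j$ of this scale satisfy Definition~\ref{def:strong}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contract}]
Write $b(g)=g\cdot\xi-\xi$, and let
\[
m_\pm=\frac1P\sum_{x\in\F_P}b(u_x^{\pm1}),\qquad m=\frac{m_++m_-}2,
\]
so that $\mu\cdot\xi=\xi+m$. Since $b(g^{-1})=-\pi(g^{-1})b(g)$, we have
\begin{equation}\label{eq:b}
\|b(u_x^{\pm1})\|\leq B\|b(u_x)\|,\qquad\|m_\pm\|\leq B\disp(\xi).
\end{equation}
This proves the second inequality. For the first, we must bound the norm of the function
\begin{equation}\label{eq:target}
x\mapsto u_x\cdot(\xi+m)-(\xi+m)=b(u_x)+\pi(u_x)m-m .
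\end{equation}

\medskip
\noindent{\bf Smoothing on $\Gamma$.}
For $F:V\to E$ and $e\in\Gamma^{(1)}$, let $\nabla F(e)=F(e_+)-F(e_-)$. By convexity $\|F-AF\|\leq\|\nabla F\|$. As $AF-JF=(A-J)(F-JF)$, we get
\[
\|F-JF\|\leq\|\nabla F\|+\kappa\|F-JF\|,
\]
and so $\|F-JF\|\leq2\|\nabla F\|$. Therefore
\begin{equation}\label{eq:smooth}
\|\nabla AF\|\leq2\|AF-JF\|\leq2\kappa\|F-JF\|\leq4\kappa\|\nabla F\|.
\end{equation}

\medskip
\noindent{\bf A function from each labelling.}
Let $\omega\in\Omega$. Closed paths in $\Gamma_\omega$ read relations of $G$. So there is a map $f_\omega:V\to G$, sending some vertex to $1$, with $f_\omega(e_+)=f_\omega(e_-)u_{\omega(e)}$ for every edge $e$. By \eqref{eq:length}, $\|\pi(f_\omega(v))^{\pm1}\|\leq B$ for all $v\in V$.

Put $F_\omega(v)=f_\omega(v)\cdot\xi$. Then $\nabla F_\omega(e)=\pi(f_\omega(e_-))\,b(u_{\omega(e)})$. For each $e$ the label $\omega(e)$ is uniformly distributed in $\F_P$, so
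\begin{equation}\label{eq:gradient}
\frac1{|\Omega|}\sum_{\omega\in\Omega}\|\nabla F_\omega\|^2\leq B^2\disp(\xi)^2 .
\end{equation}
Affine maps commute with averages, so $AF_\omega(v)=f_\omega(v)\cdot(\xi+m_v(\omega))$, where
\[
m_v(\omega)=\frac1D\Bigl(\sum_{e'_-=v}b(u_{\omega(e')})+\sum_{e'_+=v}b(u_{\omega(e')}^{-1})\Bigr).
\]
Define $Z:\Omega\times\Gamma^{(1)}\to E$ by
\begin{equation}\label{eq:Z}
\begin{split}
Z(\omega,e)&=\pi(f_\omega(e_-))^{-1}\,\nabla AF_\omega(e)\\
&=b(u_{\omega(e)})+\pi(u_{\omega(e)})\,m_{e_+}(\omega)-m_{e_-}(\omega).
\end{split}
\end{equation}
By \eqref{eq:smooth} and \eqref{eq:gradient}, $\|Z\|\leq4\kappa B^2\disp(\xi)$. Let $\bar Z(x)$ be the mean of $Z$ over the pairs $(\omega,e)$ with $\omega(e)=x$. By convexity,
\begin{equation}\label{eq:Zbar}
\|\bar Z\|\leq4\kappa B^2\disp(\xi).
\end{equation}

\medskip
\noindent{\bf Conditioning on one label.}
Fix an edge $e$, an endpoint $v$ of $e$, and $x\in\F_P$. We take means over those $\omega$ with $\omega(e)=x$. By Lemma~\ref{lem:omega}(1), for $e'\neq e$ the label $\omega(e')$ is uniformly distributed in $\F_P\setminus\{x\}$. So the mean of $b(u_{\omega(e')}^{\pm1})$ is
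\[
m_\pm+\frac{m_\pm-b(u_x^{\pm1})}{P-1}.
\]
For $e'=e$ it is $m_\pm+(b(u_x^{\pm1})-m_\pm)$. Half of the edges at $v$ are outgoing, and $P-1\geq D$. Using \eqref{eq:b}, we see that the mean of $m_v(\omega)$ differs from $m$ by at most
\[
\Bigl(\frac1D+\frac1{P-1}\Bigr)\max_\pm\|b(u_x^{\pm1})-m_\pm\|
\leq\frac{2B}D\bigl(\|b(u_x)\|+\disp(\xi)\bigr).
\]

\medskip
\noindent{\bf Conclusion.}
We compare \eqref{eq:target} with \eqref{eq:Z}. Since $\|\pi(u_x)\|+1\leq2B$, the value of \eqref{eq:target} at $x$ differs from $\bar Z(x)$ by at most
\[
\frac{4B^2}D\bigl(\|b(u_x)\|+\disp(\xi)\bigr).
\]
As a function of $x$, this has norm at most $8B^2\disp(\xi)/D$. Together with \eqref{eq:Zbar}, this proves the proposition.
\end{proof}

\section{Overlapping geodesics}\label{sec-geodesics}

It remains to find the action on a hyperbolic graph. Let $X$ be the Cayley graph of $G$ with respect to $S$. A \emph{relator} is a label-preserving map from a component of $\Theta$ to $X$; we also use this word for its image. The group $G$ acts freely on the set of relators. Let $Y$ be the graph with vertex set $G$ in which two vertices are adjacent when they lie in a common relator, and let $d_Y$ be its metric. Every edge of $X$ lies in a relator, since every generator occurs in $\Theta$.

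We use the following consequences of the graphical $C'(1/6)$ condition, due to Gruber and to Gruber--Sisto.

\begin{theorem}[{\cite[Lemma 2.13]{Gru}, \cite[Lemma 2.15, Theorem 3.1, Proposition 3.6]{GS}}]\label{thm:sc}
\leavevmode
\begin{enumerate}
\item Every relator is an isometric embedding with convex image.
\item Every embedded cycle in $X$ bounds a disc diagram in which the boundary of each face maps to an embedded cycle in a relator, and each interior arc is a piece.
\item The graph $Y$ is hyperbolic.
\item A geodesic of $X$ whose endpoints are at $d_Y$-distance $k$ is a concatenation of $k$ paths, each contained in a relator.
\end{enumerate}
\end{theorem}

An embedded path contained in two distinct relators is a piece in both. By Proposition~\ref{prop:pieces}(1), its length is less than one hundredth of the girth of either.

Coulon and Gruber showed that a bound on the powers read in the defining graph makes the action on $Y$ acylindrical, and they described the elliptic elements \cite[Section 5]{CG}. In our situation there is a short direct proof, which follows the count of colliding geodesics in \cite[Section 3]{GM}. The relators are arbitrarily large, so we may not use the number of vertices on a geodesic or in a ball. What we prove is the following.

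\begin{proposition}\label{prop:key}
\leavevmode
\begin{enumerate}
\item Let $\epsilon\geq0$ be an integer and $L=2\epsilon+6$. If $x,y\in G$ and $d_Y(x,y)=L$, then at most $9L^2+400L$ elements $g\in G$ satisfy both $d_Y(x,gx)\leq\epsilon$ and $d_Y(y,gy)\leq\epsilon$.
\item No non-trivial element of $G$ has bounded orbits in $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:G}(c)]
Let $\delta$ be an integer such that geodesic triangles in $Y$ are $\delta$-slim. It is enough to check acylindricity for vertices and for integer displacements $\epsilon_0$. If $g$ moves $x$ and $y$ by at most $\epsilon_0$, then each point of a geodesic $[x,y]$ in $Y$ is within $\epsilon_0+2\delta$ of $g[x,y]$. Comparing distances to $x$ and $gx$, we see that $g$ moves this point by at most $\epsilon=3\epsilon_0+4\delta$. If $d_Y(x,y)\geq L=2\epsilon+6$, we apply Proposition~\ref{prop:key}(1) to $x$ and the vertex of $[x,y]$ at distance $L$ from $x$. This shows that the action is acylindrical.

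In an acylindrical action on a hyperbolic graph, each element either has bounded orbits or is loxodromic \cite[Lemma 2.2]{Bow}. So the action is purely loxodromic by Proposition~\ref{prop:key}(2). The group $G$ is infinite by Theorem~\ref{thm:sc}(1), and has no non-trivial finite quotient, so it is not virtually cyclic. Hence the action is non-elementary \cite[Theorem 1.1]{Osi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
In this proof all geodesics are geodesics of $X$, and $|\cdot|$ denotes the number of edges of a path or subgraph. A relator $R$ is \emph{long} for a geodesic $\gamma$ if $|R\cap\gamma|\geq\girth(R)/3$. We first show that two nearby geodesics can only separate along a relator that is long for both. We then show that this accounts for boundedly many translates.

\medskip
\noindent{\bf Two geodesics that separate.}

\begin{lemma}\label{lem:face}
Let $\gamma,\gamma'$ be geodesics. Let $\sigma$ be a geodesic joining their initial vertices, and $\sigma'$ one joining their terminal vertices. Suppose that an edge $e$ of $\gamma$ does not lie in $\gamma'\cup\sigma\cup\sigma'$. Suppose also that every embedded cycle $c$ that passes through $e$ and lies in a relator satisfies $|c\cap(\sigma\cup\sigma')|\leq|c|/24$. Then some relator is long for both $\gamma$ and $\gamma'$.
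\end{lemma}

\begin{proof}
Removing $e$ from the quadrilateral leaves a path, made of five geodesics, that joins the endpoints of $e$ and does not use $e$. We make it embedded one geodesic at a time: when an embedded path is followed by a geodesic, we leave the path at its first vertex on that geodesic and continue along the geodesic. Adding $e$ back, we get an embedded cycle through $e$ with at most four sides, each a subpath of one of $\gamma,\sigma',\gamma',\sigma$. Let $\Sigma$ be a diagram for this cycle as in Theorem~\ref{thm:sc}(2).

We claim that each face of $\Sigma$ has at most $12$ interior arcs. We may assume that there are at least two faces. Suppress the vertices of degree two, and let $a(f)$ and $i(f)$ be the numbers of exterior and interior arcs of a face $f$. Then $i(f)\geq a(f)$. Euler's formula, in the form used by Strebel \cite{Str}, gives
\[
\sum_f\bigl(6-2a(f)-i(f)\bigr)=6+2\sum_v\bigl(\deg(v)-3\bigr)\geq6 .
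\]
If $a(f)\geq2$, the term of $f$ is at most $0$. If $a(f)=0$, or if $a(f)=1$ and the exterior arc lies in one side of the cycle, then pieces cover at least half of the boundary of $f$. In that case $i(f)>50$ and the term is negative. Each remaining face has a corner in the interior of its only exterior arc. There are at most four such faces, and each contributes at most $3$. So every term is at least $-6$, which proves the claim.

Let $c$ be the image of the boundary of the face containing $e$. It is an embedded cycle in a relator $R$. The interior arcs account for at most $12|c|/100$ of its edges. A geodesic contains at most $|c|/2$ edges of $c$, because $c$ has diameter at most $|c|/2$. Hence each of $\gamma$ and $\gamma'$ contains at least
\[
\Bigl(1-\frac12-\frac{12}{100}-\frac1{24}\Bigr)|c|\geq\frac{|c|}3\geq\frac{\girth(R)}3
\]
edges of $R$.
\end{proof}

\medskip
\noindent{\bf Counting the exceptional translates.}

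\begin{lemma}\label{lem:long}
Let $\gamma$ be a geodesic whose endpoints are at $d_Y$-distance $k\geq1$. There are at most $9k^2$ elements $g\in G$ such that some relator is long for both $\gamma$ and $g\gamma$.
\end{lemma}

\begin{proof}
By convexity, each long relator meets $\gamma$ in a subpath. No vertex of $\gamma$ lies in three long relators. Otherwise one of the three subpaths would be covered by the other two, and hence by two pieces, which is impossible as $2/100<1/3$.

Write $\gamma=\gamma_1\cdots\gamma_k$, with $\gamma_j$ contained in a relator $R_j$. If $R$ is long and different from every $R_j$, then $R\cap\gamma$ is too long to lie in a single $\gamma_j$. So it contains one of the $k-1$ division points. Thus $\gamma$ has at most $k+2(k-1)\leq3k$ long relators.

If $R$ is long for $\gamma$ and $g\gamma$, then $R$ and $g^{-1}R$ are both long for $\gamma$. This pair determines $g$, since $G$ acts freely on relators.
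\end{proof}

\medskip
\noindent{\bf Counting the translates that overlap.}
We now prove (1). Let $\gamma=\gamma_1\cdots\gamma_L$ be a geodesic from $x$ to $y$, decomposed as in Theorem~\ref{thm:sc}(4), and let $\zeta=\gamma_{\epsilon+3}\gamma_{\epsilon+4}$. The endpoints of $\zeta$ are at $d_Y$-distance $2$. Each vertex of $\zeta$ is at $d_Y$-distance at least $\epsilon+2$ from both $x$ and $y$.

Suppose that $g$ moves $x$ and $y$ by at most $\epsilon$ in $Y$. Let $\sigma$ be a geodesic from $x$ to $gx$, and $\sigma'$ one from $y$ to $gy$. By Theorem~\ref{thm:sc}(4), their vertices are within $d_Y$-distance $\epsilon$ of $x$ and $y$ respectively. So no relator meets both $\zeta$ and $\sigma\cup\sigma'$. By Lemmas~\ref{lem:face} and~\ref{lem:long}, for all but at most $9L^2$ such $g$, every edge of $\zeta$ lies in $g\gamma$.

For these $g$, the path $g^{-1}\zeta$ is a subpath of $\gamma$ or of its reverse. It has the same label as $\zeta$, and it determines $g$. Its endpoints are at $d_Y$-distance $2$, so it contains one of the $L-1$ division points of $\gamma$.

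Fix a division point and a direction, and suppose that there were more than $200$ such subpaths. Then two of them would differ by a shift $\tau$ with $1\leq\tau\leq|\zeta|/200$, so the label of $\zeta$ would have period $\tau$. One of $\gamma_{\epsilon+3}$ and $\gamma_{\epsilon+4}$ has length at least $|\zeta|/2\geq100\tau$, which contradicts Proposition~\ref{prop:pieces}(2). So there are at most $400L$ such subpaths in total, and (1) follows.

\medskip
\noindent{\bf Elements with bounded orbits.}
Suppose that $g\neq1$ and that $d_Y(1,g^j)\leq k$ for all $j$. Put $T=9k^2+1$ and $\rho=T|g|$. As $G$ is torsion-free, we can choose $j$ with $|g^j|\geq200k\rho$. Let $\gamma$ be a geodesic from $1$ to $g^j$. By Theorem~\ref{thm:sc}(4), it has a subpath of length $200\rho$ that lies in a relator. Let $\zeta$ be the middle half of this subpath.

By Lemma~\ref{lem:long}, there is $h\in\{g,g^2,\ldots,g^T\}$ such that no relator is long for both $\gamma$ and $h\gamma$. Since $h$ commutes with $g^j$, the corresponding endpoints of $\gamma$ and $h\gamma$ are joined by geodesics $\sigma,\sigma'$ of length $|h|\leq\rho$. These are at distance at least $49\rho$ from $\zeta$ in $X$. So any cycle $c$ that meets both $\zeta$ and $\sigma\cup\sigma'$ satisfies
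\[
|c\cap(\sigma\cup\sigma')|\leq2\rho\leq|c|/24 .
\]
By Lemma~\ref{lem:face}, $\zeta$ lies in $h\gamma$, and so $h^{-1}\zeta$ lies in $\gamma$.

For each vertex $v$ of $\zeta$, the word lengths $|v|$ and $|h^{-1}v|$ differ by at most $\rho$. Hence $h^{-1}\zeta$ runs in the same direction as $\zeta$, and is shifted along $\gamma$ by some $\tau\leq\rho$. We have $\tau\geq1$ because $h\neq1$. Thus the label of $\zeta$ has period $\tau$ and length $100\rho\geq100\tau$. This contradicts Proposition~\ref{prop:pieces}(2), and proves (2).
\end{proof}

\end{document}
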